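\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Hyperbolicity of surface group extensions is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

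\begin{abstract}
We prove that no algorithm can decide whether a surface bundle over a closed surface has hyperbolic fundamental group, or whether a surface-by-free group is hyperbolic. This remains so when the monodromy is known to be injective and purely pseudo-Anosov. We also show that, in suitable fixed mapping class groups, one cannot decide whether a finitely generated subgroup is convex cocompact, or whether it is purely pseudo-Anosov.
\end{abstract}

\maketitle

\section{Introduction}
Let $S=S_g$ be a closed orientable surface of genus $g\ge2$, with a marked point $p$. By the Birman sequence
$$1\to\pi_1(S)\to\Mod(S;p)\to\Mod(S)\to1,$$
each subgroup $\Gamma\le\Mod(S)$ determines an extension
$$1\to\pi_1(S)\to E_\Gamma\to\Gamma\to1 .$$
If $\Gamma$ is the fundamental group of a graph or of a closed aspherical surface, then $E_\Gamma$ is the fundamental group of an $S$--bundle over that space.

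For infinite cyclic $\Gamma$, Thurston's theorem says that $E_\Gamma$ is hyperbolic exactly when the generator is pseudo-Anosov, and this can be checked algorithmically \cite{BH95}. In general, $E_\Gamma$ is hyperbolic exactly when $\Gamma$ is convex cocompact in the sense of Farb and Mosher (see Section \ref{sub:cc}). Taylor and Tiozzo \cite{TT} proved that this is the typical case: it holds with probability tending to $1$ when $\Gamma$ is generated by independent nonelementary random walks. One would like to settle the matter for every $\Gamma$, as Thurston did for cyclic groups.

\begin{question}\label{q}
Is there an effective criterion which tells, from generators of $\Gamma\le\Mod(S)$, whether $E_\Gamma$ is hyperbolic?
\end{question}

When $E_\Gamma$ is hyperbolic, this can be confirmed in finite time; see \cite{Pap,Kim}. The issue is whether a failure of hyperbolicity always has a finite witness, such as a reducible element. We show that it does not.

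\subsection{Results}
A homomorphism to $\Mod(S_g)$ is specified by writing the images of a standard generating set as products of standard Dehn twists.

\begin{theorem}\label{th:main}
There is no algorithm which, given $g\ge2$ and an injective homomorphism $\rho\colon\Gamma\to\Mod(S_g)$, decides whether $E_{\rho(\Gamma)}$ is hyperbolic, in either of the following cases:
\begin{enumerate}
\item $\Gamma$ is a finitely generated free group;
\item $\Gamma$ is the fundamental group of a closed orientable surface.
\end{enumerate}
This holds even under the promise that $\rho(\Gamma)$ lies in a convex cocompact subgroup, so that $\rho(\Gamma)$ is purely pseudo-Anosov and $E_{\rho(\Gamma)}$ embeds in a hyperbolic group.
\end{theorem}

For arbitrary finite presentations, hyperbolicity is undecidable by the Adian--Rabin theorem, whose proof rests on the unsolvability of the word problem. The groups in Theorem \ref{th:main} have uniformly solvable word problem, and those in (2) are fundamental groups of closed aspherical $4$--manifolds.

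The proof passes through a class of $2$--complexes. Call a finite connected $2$--complex \emph{directed} if its edges are oriented, each edge lies in a $2$--cell, each $2$--cell is attached along a directed closed path of length $12$, and no directed path of length $2$ occurs twice in these attaching paths. The vertex links are then simple bipartite graphs. With regular right-angled $12$--gons as cells, the complex is locally CAT$(-1)$, so its fundamental group is torsion-free and hyperbolic.

\begin{theorem}\label{th:embed}
The fundamental group of a directed complex has a finite index subgroup $G_0$ with a homomorphism $G_0\to\Mod(S;p)$, for some closed $S$, such that the induced map $G_0\to\Mod(S)$ is injective with convex cocompact image.
\end{theorem}

A Turing machine is \emph{mortal} if it halts from every configuration, the initial state and the infinite tape being arbitrary. Hooper \cite{Hooper} proved that mortality is undecidable.

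\begin{theorem}\label{th:machine}
From a Turing machine one can compute a directed complex with fundamental group $G$, together with subgroups $F\le\Sigma\le G$, where $F$ is finitely generated and free and $\Sigma$ is a closed surface group. If the machine is mortal, then $F$ and $\Sigma$ are undistorted in $G$. Otherwise both are distorted.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Given a machine, compute $F\le\Sigma\le G$. Enumerate the finite index subgroups $G_0\le G$, the genera $g$, and the homomorphisms $\rho\colon G_0\to\Mod(S_g)$. For each triple, write down a presentation of the associated extension of $\pi_1(S_g)$ by $G_0$. Run in parallel on all of these Papasoglu's procedure \cite{Pap}, which halts exactly on presentations of hyperbolic groups. By Theorems \ref{th:embed} and \ref{th:cc}, it halts on some triple. That $\rho$ is injective, since a nontrivial element of its kernel would produce a copy of $\Z^2$, and so its image is convex cocompact.

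Now restrict $\rho$ to $F\cap G_0$, or to the orientation subgroup of $\Sigma\cap G_0$. By Theorem \ref{th:machine} and observation \eqref{ob:sub} below, the resulting extension is hyperbolic if and only if the machine is mortal.
\end{proof}

\begin{remark}
The reduction has to produce both answers. It therefore yields surface bundles over surfaces with hyperbolic fundamental group, and finitely generated free, purely pseudo-Anosov groups that are not convex cocompact. Farb and Mosher \cite{FM} asked about both; see also \cite{BBKL,DDLRS}. The closest earlier work is the construction by Kent and Leininger \cite{KL24} of purely pseudo-Anosov surface subgroups, which we do not use.
\end{remark}

Several ideas in the proofs come from elsewhere. The regluings in Section \ref{sec:embed} come from the action of a right-angled Artin group by twists, as in \cite{CLM}. The polytope we use appears in work on maps from hyperbolic manifolds to the circle \cite{BM,IMM}. The principle that a sparse cone locus of angle less than $2\pi$ does not destroy negative curvature is due to Gromov and Thurston \cite{GT}. The presentations in Section \ref{sec:machine} follow Rips \cite{Rips}, with Wise's device of forbidding repeated two-letter words \cite{Wise}. Distorted surface subgroups built from right-angled polygons also appear in \cite{Dular}.

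\subsection{Further applications}
In Theorem \ref{th:main} the genus is part of the input. For general finitely generated subgroups it can be fixed.

\begin{theorem}\label{th:fixed}
For each of the following properties there is a closed surface $S$ such that no algorithm decides whether a finite subset of $\Mod(S)$ generates a subgroup with that property:
\begin{enumerate}
\item being convex cocompact;
\item being purely pseudo-Anosov.
\end{enumerate}
\end{theorem}

The genus that we obtain is very large, and we do not know what happens in small genus. Theorem \ref{th:fixed} is proved in Section \ref{sec:fixed}.

\section{Background}
\subsection{Convex cocompact subgroups}\label{sub:cc}
A subgroup of $\Mod(S)$ is \emph{purely pseudo-Anosov} if all its elements of infinite order are pseudo-Anosov. The following combines \cite{FM,KL08,Ham,BBKL}.

\begin{theorem}\label{th:cc}
For a finitely generated $\Gamma\le\Mod(S)$, each of these conditions is equivalent to convex cocompactness:
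\begin{enumerate}
\item $E_\Gamma$ is hyperbolic;
\item the orbit map from $\Gamma$ to the curve graph is a quasi-isometric embedding;
\item $\Gamma$ is purely pseudo-Anosov and undistorted in $\Mod(S)$.
\end{enumerate}
\end{theorem}

By (2), if $H$ is a finitely generated subgroup of a convex cocompact group $\Gamma$, then
\begin{equation}\label{ob:sub}
H\text{ is convex cocompact}\iff H\text{ is undistorted in }\Gamma .
\end{equation}

\subsection{Hyperbolic spaces and groups}
We need four general results.

\begin{theorem}[Gromov; see {\cite[Theorem A.1]{Coulon}}]\label{th:CH}
Let $\sigma>10^7\delta$. A simply connected length space in which every ball of radius $\sigma$ satisfies the four point inequality with constant $\delta$ is $300\delta$--hyperbolic.
\end{theorem}

\begin{theorem}[Osin {\cite[Theorem 1.1]{Osin}}]\label{th:filling}
Let $G$ be hyperbolic relative to subgroups $H_j$, and let $1\neq w\in G$. There is a finite subset of $G\setminus\{1\}$ such that, whenever subgroups $N_j\lhd H_j$ avoid it, $w$ is not in the normal closure of the $N_j$.
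\end{theorem}

\begin{theorem}[I.~Kapovich \cite{Kap}]\label{th:acyl}
In a finite acylindrical graph of hyperbolic groups whose edge monomorphisms are quasi-isometric embeddings, the vertex groups are quasiconvex in the fundamental group.
\end{theorem}

Here \emph{acylindrical} means that all sufficiently long segments of the Bass--Serre tree have trivial pointwise stabilizer.

\begin{theorem}[Agol \cite{Agol}]\label{th:agol}
A compact nonpositively curved cube complex with hyperbolic fundamental group has a finite cover that is special in the sense of \cite{HW}. In particular, in this cover no hyperplane crosses itself or directly self-osculates.
\end{theorem}

\subsection{Two pentagons and a polytope}\label{sub:pentagons}
Indices $i$ lie in $\Z/5$ and are called \emph{colors}. Let $P$ be the regular right-angled hyperbolic pentagon, colored so that side $i$ meets sides $i\pm2$. For $q\ge2$, form a complex $B_q$ from one copy of $P$ for each \emph{label} $\lambda\in\{0,\dots,q-1\}^5$, identifying side $i$ of two copies when their labels agree away from coordinate $i$. The vertex links are the complete bipartite graph $K_{q,q}$.

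The universal cover $\Delta$ of $B_q$ is Bourdon's building \cite{Bourdon}, a CAT$(-1)$ space. Its pentagons are called \emph{chambers}, and any two lie in an \emph{apartment}, a tiled isometric copy of $\HH^2$. Distinct chambers are \emph{$i$--adjacent} if they share side $i$. Since $\Delta$ is simply connected, closed galleries are generated by those of length three at an edge and those of length four around a vertex.

Let $\bP\subset\HH^4$ be the right-angled polytope of finite volume dual to the rectified $4$--simplex \cite{PV,IMM}. It has ten facets, and its graph of nonadjacent facets is the Petersen graph. So we can name the facets, and the reflections in them, $b_i$ and $f_i$, in such a way that the reflection group is
$$R=\langle\, b_i,f_i \mid b_i^2,\ f_i^2,\ [b_i,b_{i+2}],\ [f_i,f_{i+1}],\ [b_i,f_j]\ (i\ne j)\,\rangle .$$
There are five ideal vertices. The link of the $i$th is a cube whose pairs of opposite faces are $\{b_i,f_i\}$, $\{f_{i-1},f_{i+1}\}$ and $\{b_{i-2},b_{i+2}\}$.

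Let $\Pi$ be a second pentagon, colored so that side $i$ meets sides $i\pm1$. The five faces $(\text{side }i)\times(\text{side }i)$ of $P\times\Pi$ are disjoint. Truncating them gives the same simple polytope as truncating the ideal vertices of $\bP$. Hence
\begin{equation}\label{eq:product}
\bP\cong(P\times\Pi)\setminus\bigcup_i(\text{side }i)\times(\text{side }i),
\end{equation}
with $b_i$ corresponding to $(\text{side }i)\times\Pi$ and $f_i$ to $P\times(\text{side }i)$.

\section{Proof of Theorem \ref{th:embed}}\label{sec:embed}
We first treat $Q=\pi_1(B_q)$. Over each chamber we place a surface tiled by copies of $\Pi$, in which the edges of each color form arcs. On crossing side $i$ we cut along the arcs of color $i$ and reglue. By \eqref{eq:product}, the total space over an apartment is then hyperbolic away from a cone locus, which we arrange to be sparse.

\subsection{Surfaces over the chambers}
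Let
$$W=\langle\, x_0,\dots,x_4\mid x_i^2,\ x_0x_1x_2x_3x_4\,\rangle,$$
a cocompact Fuchsian group. A tuple $M=(M_0,\dots,M_4)$ in a group is \emph{admissible} if each $M_{i-1}^{-1}M_i$ has square $1$. It then defines a homomorphism $\xi$ on $W$ by $x_i\mapsto M_{i-1}^{-1}M_i$. We often write $x_i$ for this image, and put $c_i=x_ix_{i+1}=M_{i-1}^{-1}M_{i+1}$.

Let $T_i$ replace $M_i$ by $M_ic_i$. This permutes the admissible tuples and commutes with $T_{i\pm2}$. So, given $M$, an integer $k$ and a base chamber $C_0$, there is a unique way to assign tuples to the chambers of $\Delta$ with $M(C_0)=M$ and
\begin{equation}\label{eq:flip}
M(C')=T_i^{\,k(\lambda_i(C')-\lambda_i(C))}M(C)\qquad\text{when $C,C'$ are $i$--adjacent.}
\end{equation}
Write $\xi_C$ for the homomorphism defined by $M(C)$.

We will work in $\PGL_2(\Z_5)$, over the $5$--adic integers. Put $\tau=\mathrm{tr}^2/\det$. The traceless matrices
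$$X_0=\mat0{-4}10,\ X_1=\mat101{-1},\ X_2=\mat6{-4}3{-6},\ X_3=\mat64{-3}{-6},\ X_4=\mat10{-1}{-1}$$
have scalar product $X_0X_1X_2X_3X_4$, and each $-\det X_i$ is a nonzero square mod $5$. The values of $\tau(X_iX_{i+1})$ are $-4,\frac83,16,\frac83,-4$. Let $\cU$ be the set of homomorphisms $\xi\colon W\to\PGL_2(\Z_5)$ with $\xi(x_i)\equiv X_i\bmod 25$. For $\xi\in\cU$, each $\tau(c_i)-1$ has valuation exactly $1$.

Let $n\ge2$ and $\Omega=\mathbb{P}^1(\Z/5^n)$. Given $M$, form a surface $S(M)$ from copies of $\Pi$, called \emph{tiles}, indexed by $\Omega\times\{+,-\}$. Side $i$ of $(\omega,+)$ is glued to side $i$ of $(M_i\omega,-)$ by the identity. Let $J_i$ be the union of the edges of color $i$. Note that $J_i$ and $J_{i+2}$ are disjoint.

\begin{lemma}\label{lem:arcs}
If $\xi\in\cU$, then $S(M)$ is a closed, connected, orientable surface of genus at least $2$, and each $J_i$ consists of two disjoint arcs.
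\end{lemma}

\begin{proof}
The edges of $J_i$ correspond to $\Omega$, and its vertices to the orbits of $x_i$ and the orbits of $x_{i+1}$. So its components correspond to the orbits of $\langle x_i,x_{i+1}\rangle$, and a component is an arc if the orbit contains a fixed point of $x_i$.

As $\tau(c_i)\equiv1$ and $-3$ is not a square mod $5$, the element $c_i$ lies in an unramified nonsplit torus. Modulo $5^n$ this torus acts simply transitively on the $6\cdot5^{n-1}$ points of $\Omega$. The ratio $\zeta$ of the eigenvalues of $c_i$ satisfies $\zeta^2+\zeta+1=\zeta(\tau(c_i)-1)$. Hence $\zeta$ has order $3$ mod $5$ and $\zeta^3-1$ has valuation $1$. So $c_i$ has two orbits, of odd length $3\cdot5^{n-1}$, and they are the preimages of its orbits on $\mathbb{P}^1(\Z/5)$.

The involution $x_i$ inverts $c_i$ and has two fixed points. If it fixes a point of an orbit, it reflects that odd cycle and fixes exactly one point of it. So it preserves both orbits and has a fixed point in each, which proves the claim about $J_i$.

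Modulo $5$, the orbits of $c_0$ are $\{0,1,\infty\}$ and $\{2,3,4\}$, and $X_2(\infty)=2$. So the surface is connected. The signs of the tiles orient it, and its Euler characteristic is $2|\Omega|-5|\Omega|+5(|\Omega|/2+1)<0$.
\end{proof}

Suppose that $\xi_C\in\cU$ for all $C$, and put $S_C=S(M(C))$. The complement of $J_i$ does not depend on $M_i$. So if $C$ and $C'$ are $i$--adjacent, collapsing each arc of $J_i$ to a point turns $S_C$ and $S_{C'}$ into the same surface. This gives a homotopy equivalence $S_C\to S_{C'}$ preserving the orientation and the center $p$ of a chosen tile. These equivalences are compatible at an edge, where all the surfaces have a common collapse. They are compatible around a vertex for the same reason, on collapsing $J_i\cup J_{i+2}$. Thus all the groups $\pi_1(S_C,p)$ are identified with $\pi_1(S,p)$, where $S=S_{C_0}$.

The $T_i$ permute the finite set of admissible tuples mod $5^n$. Hence there is a finite index subgroup $Q_0\le Q$ with $M(\gamma C)\equiv M(C)\bmod 5^n$ for all $\gamma\in Q_0$ and all $C$. Since then $S_{\gamma C}=S_C$, we obtain a monodromy
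$$\rho\colon Q_0\to\Mod(S;p).$$

\subsection{Choosing the parameters}
Fix an apartment $A$. Consider triples $(C,m,\pm)$, where $C$ is a chamber of $A$ and $m$ lies in the group containing the $M_i$. Let $b_i$ replace $C$ by its $i$--adjacent chamber in $A$, and let $f_i$ exchange $(C,m,+)$ with $(C,M_i(C)m,-)$. Admissibility and \eqref{eq:flip} show that this defines a right action of $R$. The same rules define an action with $m\in\Omega$.

Let $K\lhd R$ consist of the elements that have an even number of letters $f_i$ and become trivial when these letters are deleted. For $w\in K$, define the \emph{holonomy} $h_{A,C}(w)$ by
$$(C,1,+)\cdot w=(C,h_{A,C}(w),+).$$
This is an antihomomorphism on $K$. If $u\in R$ has an even number of letters $f_i$, then $h_{A,C}(uwu^{-1})$ is conjugate to $h_{A,Cu}(w)$.

\begin{lemma}\label{lem:universal}
Fix $A$, $C$ and $1\ne w\in K$. Take $M(C)$ to be a tuple in $W$ with $\xi_C$ the identity, and define the other tuples by \eqref{eq:flip}. Then $h_{A,C}(w)\ne1$ for all large $k$.
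\end{lemma}

\begin{proof}
Identify the chambers of $A$ with the elements of $\langle b_0,\dots,b_4\rangle$, with $C$ as the identity. For a finite convex set of chambers containing $C$, the corresponding translates of $\bP$ form a convex right-angled polytope. Let $K'$ be the even subgroup of the group generated by reflections in its facets of type $f$. We take the set large enough that $w\in K'$. The group $K'$ is geometrically finite, hence hyperbolic relative to its maximal parabolic subgroups.

Each wall of $A$ that separates two of our chambers gives an ideal vertex of the polytope, and distinct walls give inequivalent ones. If the wall has color $i$, the facets of type $f$ at this vertex are translates of $f_{i-1}$, $f_{i+1}$, $f_i$ and $f_i'=b_if_ib_i$, which we denote by the same letters. The stabilizer of the vertex in $K'$ is $\Z^2\rtimes\{\pm1\}$. By \eqref{eq:flip}, the translation
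$$\mu=f_if_i'\,(f_{i+1}f_{i-1})^{kd}$$
has trivial holonomy, where $d\ne0$ is the change of $\lambda_i$ across the wall. The subgroup $\langle\mu\rangle$ is normal in the stabilizer, and for large $k$ it avoids any given finite set of nontrivial elements. By Theorem \ref{th:filling}, $w$ survives in the quotient $\bar K'$ of $K'$ by all the elements $\mu$.

By induction along galleries from $C$, the relations $\mu=1$ show that $\bar K'$ is generated by the even subgroup of $\langle f_0,\dots,f_4\rangle$. The holonomy factors through $\bar K'$ and maps this subgroup bijectively to $W$. So it is injective on $\bar K'$.
\end{proof}

\begin{lemma}\label{lem:parameters}
Let $\cF\subset K\setminus\{1\}$ be finite. There are $M$ in $\PGL_2(\Z_5)$ and integers $k$ and $n\geq2$ such that $\xi_C\in\cU$ for all $C$, and
$$\tau(h_{A,C}(w))\not\equiv4\bmod 5^n\qquad\text{for all $A$, all $C$ in $A$, and all $w\in\cF$.}$$
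\end{lemma}

\begin{proof}
The holonomy of $w$ depends only on $k$, on $\xi_C$, and on the labels of the chambers of $A$ near $C$. So there are finitely many sequences $(u^j_k)_k$ in $W$ such that each holonomy in question is $\xi_C(u^j_k)$ for some $j$. For $\xi\in\cU$, set
$$\Phi_j(\xi,s)=\tau(\xi(u^j_{3s}))-4 .$$

View $\PGL_2$ as a matrix group by the adjoint representation, in which $\tau$ is the trace plus $1$. Each $c_i^3$ is congruent to $1$ mod $5$. For a matrix $c\equiv1\bmod5$, the expression $c^s=\sum_l\binom sl(c-1)^l$ is a power series in $s$, congruent to $1$ mod $5$, with integral coefficients tending to $0$. The same holds when the entries of $c$ are themselves such series. Applying this to each step \eqref{eq:flip}, we see that $\Phi_j(\xi,\cdot)$ is a power series with coefficients in $\Z_5$ that tend to $0$ and depend continuously on $\xi$.

We claim that for some $\xi\in\cU$ none of these series vanishes. By Lemma \ref{lem:universal}, there is an integer $s$ with all $u^j_{3s}\ne1$. Given traceless matrices $Y_0,Y_1,Y_2$ and any matrix $U$, put
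$$Y=Y_0Y_1Y_2,\qquad Y_3=YU-UY,\qquad Y_4=YY_3 .$$
These $Y_i$ are traceless, and when invertible they define a projective representation of $W$. For nonscalar $Y$, every matrix trace-orthogonal to $1$ and $Y$ has the form $YU-UY$. So both $(X_i)$ and a Fuchsian representation arise in this way. The latter is faithful and has no parabolics. Hence $\mathrm{tr}^2-4\det$, evaluated on $u^j_{3s}$, is a nonzero rational polynomial in the entries of $Y_0,Y_1,Y_2,U$. Its $5$--adic zero set is nowhere dense, and the claim follows.

Among such $\xi$, choose one that minimizes the sum of the orders of vanishing $d_j$ of the series at $s=0$. On a neighborhood $\cU'$ of $\xi$ in $\cU$, the coefficient of $s^{d_j}$ in $\Phi_j$ has constant finite valuation $v_j$. By minimality the lower coefficients vanish on $\cU'$. So for $e>\max_j v_j$, the number $\Phi_j(\xi',5^e)$ has valuation $ed_j+v_j$ for every $\xi'\in\cU'$.

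Take $M$ defining $\xi$, and $k=3\cdot5^e$. Then $M(C)\equiv M\bmod5^{e+1}$ for all $C$, so for large $e$ every $\xi_C$ lies in $\cU'$. Finally take $n\ge2$ greater than all $ed_j+v_j$.
\end{proof}

\subsection{The total space over an apartment}
Assume that all $\xi_C$ lie in $\cU$, and fix an apartment $A$. The group $R$ acts transitively on the triples $(C,\omega,\pm)$. Let $\Theta\le K$ be the stabilizer of some $(C,\omega,+)$, and let $Z$ be the topological space $\Theta\backslash\HH^4$. It has one copy of $\bP$ for each triple. By \eqref{eq:product}, it is the union over the chambers $C$ of $A$ of the spaces
$$(P\times S_C)\setminus\bigcup_i(\text{side }i)\times J_i .$$

\begin{lemma}\label{lem:topology}
Each cusp section of $Z$ is a metric product $\Lambda\times\R$, where $\Lambda$ is a $2$--sphere made of at most $4|\Omega|$ flat rectangles. The inclusions $S_C\to Z$ induce isomorphisms on $\pi_1$, compatible with the identifications above.
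\end{lemma}

\begin{proof}
A cusp corresponds to a wall of $A$, of some color $i$, and an arc of $J_i$. The reflections $b_{i\pm2}$ move along the wall without changing $M_{i-1},M_i,M_{i+1}$, and give the factor $\R$. The gluings $f_{i\pm1}$ join the tiles around the arc into one cycle. The two sides of the wall give two such annuli, which $b_i$ joins into one annulus. Finally $f_i$ folds each of its boundary circles onto an arc. The result is a sphere.

Form $\hat Z$ from the spaces $P\times S_C$ by collapsing the arcs of $J_i$ over each point of side $i$, instead of removing them. The collapses are homotopy equivalences and $A$ is contractible, so by van Kampen's theorem each $S_C\to\hat Z$ is an isomorphism on $\pi_1$. The space $Z$ is obtained from $\hat Z$ by removing lines with disjoint neighborhoods $\mathrm{cone}(\Lambda)\times\R$. This does not change $\pi_1$.
\end{proof}

Let $N\le\Theta$ be generated by the elements with a fixed point in $\HH^4$. By Armstrong's theorem \cite{Arm}, $N\backslash\HH^4$ is the universal cover of $Z$. Let $Y_A$ be the graph dual to its tiling by copies of $\bP$. The vertices of $Y_A$ over a chamber $C$ are the tiles of the universal cover of $S_C$. The valence is at most $10$, and $\pi_1(S)$ acts freely on the vertices, preserving the projection to $A$.

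\begin{proposition}\label{prop:hyperbolic}
The parameters $M,k,n$ can be chosen so that the graphs $Y_A$ are hyperbolic, with a constant independent of $A$.
\end{proposition}

\begin{proof}
We use three kinds of model space:
\begin{enumerate}
\item[(a)] $\HH^4$;
\item[(b)] its quotient by a rotation of angle $\pi$ about a plane;
\item[(c)] $(\Lambda\times\R)\times[0,\infty)$ with the length metric $dr^2+e^{2r}dy^2$, where $\Lambda$ is a compact geodesic space of diameter at most $1$.
\end{enumerate}
All are $\delta_0$--hyperbolic for a universal $\delta_0$. For (b), doubling the angle is a bilipschitz map to $\HH^4$. For (c), join $(y_1,r_1)$ to $(y_2,r_2)$ by descending to the level
$$u_{12}=\max\{0,\min\{r_1,r_2,-\log d(y_1,y_2)\}\},$$
crossing, and ascending. Triangles of such paths are uniformly slim. For the vertical parts this follows from $u_{12}\ge\min\{u_{13},u_{23}\}-\log2$. A horizontal part has length at most $1$ unless it lies at level $0$, where the space is within distance $1$ of a line. Nearby points are joined by short paths, so the criterion \cite[Proposition 3.1]{Bow} applies.

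Fix $\sigma>10^7\delta_0$ and an $R$--invariant family of disjoint horoballs at the ideal vertices. The \emph{depth} of a point is its distance from their complement. Let $\cF$ be the finite set of nontrivial elements of $K$ that move some point of $\bP\cup f_0\bP$ of depth at most $10\sigma$ by at most $8\sigma$. Choose $M,k,n$ by Lemma \ref{lem:parameters}. Then choose $t\ge20\sigma$ such that, at depth $t$, all the spheres $\Lambda$ have diameter at most $1$. This $t$ does not depend on $A$.

Let $\HH_t$ be the set of points of depth at most $t$, with its path metric. Since $R$ acts geometrically on $\HH_t$, the graph $Y_A$ is uniformly quasi-isometric to the simply connected space $N\backslash\HH_t$. By Theorem \ref{th:CH}, it suffices to show that each $\sigma$--ball there is isometric to a ball in a model.

Modulo $5^n$, the holonomy of an element of $\Theta$ fixes $\omega$, so it is triangular in a suitable fixed basis. The ratio of the diagonal entries is a homomorphism $\chi\colon\Theta\to(\Z/5^n)^\times$. A nontrivial element of $K$ with a fixed point is conjugate in $R$ to some $f_{i-1}f_i$. Its holonomy is traceless, so $\chi=-1$ on those lying in $\Theta$. Hence $\chi(N)\subset\{\pm1\}$. Also, $\chi=1$ implies $\tau\equiv4$. By Lemma \ref{lem:parameters} and the conjugation rule for holonomy, \emph{no nontrivial element of $N\cap\ker\chi$ moves a point of depth at most $10\sigma$ by at most $8\sigma$.}

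The $\sigma$--ball about the image of a point $x$ is determined by the elements of $N$ moving $x$ by at most $4\sigma$. Suppose first that $x$ has depth at most $10\sigma$. If $\nu,\nu'$ are nontrivial such elements, then $\chi(\nu)=\chi(\nu')=-1$, and so $\nu\nu'=1$. Thus there is at most one, and it is an involution. We are in case (a) or (b).

If $x$ is deeper, these elements preserve the horoball containing $x$. The cusp sections of $Z$ are simply connected, so they lift isometrically to the universal cover. We are then in case (c).
\end{proof}

\begin{proposition}\label{prop:building}
With these parameters, $\rho$ induces an injection $Q_0\to\Mod(S)$ with convex cocompact image.
\end{proposition}

\begin{proof}
Fix a hyperbolic metric on each of the finitely many surfaces $S_C$, and write $\ell_C$ for geodesic length. Let $1\ne\alpha\in\pi_1(S)$ and $\gamma\in Q_0$. Take a minimal gallery $C_0,\dots,C_m=\gamma C_0$ in an apartment $A$. Below, ``uniform'' means independent of $\alpha$ and $\gamma$.

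The edges of type $b_i$ give uniform, equivariant quasi-isometries between the universal covers of adjacent surfaces. So there are vertices $y_j$ of $Y_A$ over $C_j$, uniformly close to the axis of $\alpha$, with $d(y_j,y_{j+1})$ uniformly bounded. As $d(y_j,y_l)\ge|j-l|$, they form a uniform quasigeodesic. Moreover $d(y_0,\alpha y_0)$ is bounded in terms of $\alpha$.

We claim that the Gromov product $(y_m\cdot\alpha y_m)_{y_0}$ is also bounded in terms of $\alpha$. If it is large, then $\alpha$ moves every point of a long initial segment of $[y_0,y_m]$ by at most a constant $D(\alpha)$. Let $z$ be a vertex in the middle of the segment. For $1\le l\le L$, with $LD(\alpha)$ much smaller than the length of the segment, slimness of quadrilaterals puts $\alpha^lz$ uniformly close to $[y_0,y_m]$, and so to some $y_j$. But $\alpha^lz$ and $z$ lie over the same chamber, so $\alpha^lz$ is uniformly close to $z$. The action is free and the valence is bounded, so $L$ is uniformly bounded. This proves the claim.

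Over $C_m$ there is a path from $y_m$ to $\alpha y_m$ whose length is at most a uniform multiple of $\ell_{C_m}(\alpha)$. It stays at distance at least $m$ from $y_0$. By the claim and \cite[III.H.1.6]{BH}, its length is exponential in $m$. Since $m$ is comparable to the word length $|\gamma|$, there are a uniform $\kappa>1$ and constants $c(\alpha)>0$ with
$$\ell_{C_0}(\rho(\gamma)\alpha)\ge c(\alpha)\,\kappa^{|\gamma|}\qquad\text{for all }\gamma\in Q_0 .$$
As $Q_0$ is torsion-free, $\rho(\gamma)$ has no periodic curve when $\gamma\ne1$, and is therefore pseudo-Anosov. Each generator of $\Mod(S)$ changes lengths by a bounded factor, so the inequality also shows that the image is undistorted. Now apply Theorem \ref{th:cc}.
\end{proof}

\subsection{Directed complexes}
We can now finish the argument.

\begin{proof}[Proof of Theorem \ref{th:embed}]
Let $X$ be directed. By Proposition \ref{prop:building} and \eqref{ob:sub}, it suffices to embed a finite index subgroup of $\pi_1(X)$ as an undistorted subgroup of some $\pi_1(B_q)$.

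Pass to the cover defined by signed length mod $12$. The vertices now have types in $\Z/12$, which increase by $1$ along each edge. At each vertex of even type, and for each directed path $ee'$ through it that occurs in no cell, attach a new $12$--gon along $ee'$, with its other ten edges new. This does not change $\pi_1$. The complex is still directed, and the links at vertices of even type are now complete bipartite.

In the tiling of $\HH^2$ by $P$, take four consecutive edges along a wall, and let $D$ be the union of the eight pentagons containing them. Then $D$ is a right-angled $12$--gon, and each of its pentagons contains either one corner of $D$ or two consecutive corners. Identify each cell of $X$ with $D$, according to types. This makes $X$ a locally CAT$(-1)$ complex of colored pentagons. All links are complete bipartite except possibly at the original vertices of odd type, which we call \emph{singular}. No pentagon contains two singular vertices.

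Cut each pentagon into five squares by joining its center to the midpoints of its sides. By Theorem \ref{th:agol} we may assume that this square complex is special. For a pentagon $c$, let $\eta_i(c)$ be the hyperplane crossing the segment from the center to side $i$. At a vertex where colors $i$ and $j$ meet, $\eta_i(c)$ is dual to the half-edge of $c$ of color $j$. By specialness, two pentagons at this vertex have the same $\eta_i$ if and only if they share that half-edge.

Number the hyperplanes by distinct elements of some $\Z/q$, and let $e_0,\dots,e_4$ be the standard basis of $(\Z/q)^5$. On the star of such a vertex, consider the function $c\mapsto\eta_i(c)e_i+\eta_j(c)e_j$. On overlaps of open stars these functions differ by locally constant functions. So, after passing to a finite cover, they are restrictions of one function $\lambda$, up to additive constants. Sending $c$ to the chamber with label $\lambda(c)$ defines a map $X\to B_q$ that is injective on links.

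Consider the image in $\Delta$ of a geodesic of $\tilde X$. It is locally geodesic except at singular vertices, because a complete bipartite subgraph of $K_{q,q}$ is isometrically embedded. At a singular vertex its angle is at least $\pi/2$, by injectivity on links. Let $a$ be the side length of $P$, so that $\cosh a=(1+\sqrt5)/2$. The open star of a vertex contains the open ball of radius $a$, so singular vertices are at least $2a$ apart.

Now $e^{2a}>8>\sin^{-2}(\pi/8)$. By induction and comparison with $\HH^2$, the geodesic from the initial point to a break point meets the preceding segment at angle at most $\pi/4$, and so meets the next segment at angle at least $\pi/4$. Therefore each segment, of length $\ell$ say, increases the distance from the initial point by at least $\ell+2\log\sin(\pi/8)$. For $\ell\ge2a$ this is a definite fraction of $\ell$. So $\tilde X\to\Delta$ is a quasi-isometric embedding. Since $\pi_1(X)$ is torsion-free, the induced homomorphism is injective.
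\end{proof}

\section{Proof of Theorem \ref{th:machine}}\label{sec:machine}
We build a graph of groups in which each step along an annulus executes one instruction of the machine and lengthens the word.

\subsection{Directed presentations}\label{sub:presentations}
Suppose that some of the generators of a presentation form an alphabet $\cL=\mathcal{T}\times\Z/n$, so that each letter has a \emph{type} and an \emph{index}. Any reduced word in the generators can be written as $r=s_1s_2^{-1}\cdots s_{k-1}s_k^{-1}$, where $k$ is even, each $s_j$ is a generator or empty, and $s_1,s_k\notin\cL$. We consider relations
\begin{equation}\label{eq:relation}
r=V_0V_1^{-1}\cdots V_kV_{k+1}^{-1},
\end{equation}
where the \emph{blocks} $V_j$ are positive words in $\cL$. We require consecutive blocks to begin with letters of different types, and to end with letters of different types.

With new generators $y_0,\dots,y_k$, relation \eqref{eq:relation} is equivalent to the relators
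$$y_0V_0,\qquad y_{j-1}s_jy_jV_j\ \ (j\text{ odd}),\qquad y_js_jy_{j-1}V_j\ \ (j\text{ even}),\qquad y_kV_{k+1},$$
where $1\le j\le k$. This is seen by eliminating the $y_j$ in order. We give each block the length $9$, $10$ or $11$ that makes its relator have length $12$. By our requirements, no two-letter word involving a $y_j$ is repeated. So the presentation complex is directed, provided that every generator occurs and that no two-letter word is repeated among the blocks.

The last condition is easy to arrange. Suppose that the relations come in families of size at most $n$, that the number of families and the lengths of the words $r$ are bounded independently of $n$, and that the types of all letters in the blocks are prescribed. In the $l$th relation of a family, let each block start with index $l$. Let the difference of consecutive indices be a residue depending injectively on the family, the block and the position, as is possible for large $n$. A two-letter word then determines all of these, and $l$. We always choose indices in this way.

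\subsection{The group of a machine}
A \emph{two-stack machine} is a finite directed graph, whose vertices are called states and whose edges, called instructions, are labeled $\mathrm{push}_j(\gamma)$ or $\mathrm{pop}_j(\gamma)$. Here $j\in\{1,2\}$ and $\gamma$ lies in a finite set of symbols. In a directed path, match the pushes and pops of each stack like parentheses. The path is \emph{executable} if matched instructions carry the same symbol. Equivalently, it can be run from some initial contents of the stacks.

A Turing machine becomes a two-stack machine by storing the two halves of the tape on the stacks. By compactness, it is mortal if and only if the lengths of executable paths are bounded. Fix such a two-stack machine.

A \emph{$j$--kind} is either a marker $m_\gamma$, one for each symbol, or a bracket $b$. It belongs to stack $j$, and is flagged as \emph{awake} or \emph{asleep}. There are also two \emph{blank} kinds. The type of a letter is a pair consisting of a state and a kind. Let $F$ be the free group on $\cL$.

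For each instruction $\iota$, from a state $u$ to a state $u'$, we define a graph $\cA_\iota$. Each edge is labeled by a letter of state $u$ and has an \emph{output}, a word in the nonblank kinds. Below, $\kappa$ is the kind of the letter, and it is omitted from outputs when blank. The symbols $m_\gamma$ and $b$ denote awake $j$--kinds.

\smallskip
\noindent\emph{For $\mathrm{push}_j(\gamma)$}, there is one vertex, with a loop for each letter. If $\kappa$ is an awake $j$--kind, the output is $m_\gamma\, b\,\kappa'\,b^{-1}$, where $\kappa'$ is $\kappa$ put to sleep. Otherwise it is $m_\gamma\kappa$.

\smallskip
\noindent\emph{For $\mathrm{pop}_j(\gamma)$}, there are two vertices, \emph{out} and \emph{in}.
\begin{itemize}
\item A letter of kind $b$ labels one edge, from \emph{out} to \emph{in}, with empty output.
\item A letter of kind $m_\gamma$ labels a loop at each vertex, with empty output. The other awake markers of stack $j$ label no edges.
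\item A letter of asleep $j$--kind labels a loop at \emph{out} with output $\kappa$, and a loop at \emph{in} whose output is $\kappa$ woken up.
\item Every other letter labels a loop at each vertex, with output $\kappa$.
\end{itemize}

Let $\cA$ be the disjoint union of these graphs. The labels define an immersion from $\cA$ to the rose on $\cL$. Take a generator $t$ for each vertex of $\cA$. For each edge $e$ of $\cA_\iota$ from $t$ to $t'$ with label $a$, impose the relation
\begin{equation}\label{eq:edge}
t\,a\,t'^{-1}=\beta(e),\qquad\beta(e)=V_0V_1^{-1}V_2V_3^{-1}V_4V_5^{-1},
\end{equation}
with blocks made of letters of state $u'$. The nonblank letters of $\beta(e)$ spell the output of $e$, and each sits in the middle of its own block. Even blocks begin and end with one blank kind, and odd blocks with the other. The relations fall into families indexed by the index of $a$, so Section \ref{sub:presentations} applies.

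Next we enlarge $F$ to a surface group. Let $d>|\cL|$ and $m=2d+1$. Take generators $z_l$ for $l\in\Z/6m$, and identify $\cL$ with $\{z_1,\dots,z_{|\cL|}\}$. Put
$$\Sigma=\Big\langle\, z_l\ \Big|\ \prod_{i=0}^{5}z_{j+im}\,z_{j+im+d}\quad(0\le j<m)\Big\rangle .$$
The two-letter subwords of these cyclic relators are the $z_lz_{l+d}$ and $z_lz_{l+d+1}$, each occurring once. So the link is a single circle, and the presentation complex is a closed surface. None of these subwords has both letters in $\cL$. Hence the rose on $\cL$ is an embedded, locally convex subgraph of a locally CAT$(-1)$ surface. Its lifts are disjoint convex trees, so $F$ is quasiconvex and malnormal in $\Sigma$.

Let $G$ be obtained from $\Sigma$ by adding the generators $t$ and the relations \eqref{eq:edge}. It is the fundamental group of a directed complex, which can be computed from the machine.

\begin{lemma}\label{lem:blocks}
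Let $\ell$ be a reduced edge path in $\cA$. When $\beta(\ell)$ is freely reduced, each block loses at most one end letter. The reduced word determines the blocks and their positions in it.
\end{lemma}

\begin{proof}
Each $\beta(e)$ is reduced. Consecutive edges meet in a word $V^{-1}V'$ with $V,V'$ distinct blocks, and at most one pair of letters cancels, since two letters determine a block. Now take three letters from the middle of a block $V$. Wherever they occur in the reduced word, two consecutive ones lie within a single block. That block is $V$, in the same position. The same holds for $V^{-1}$.
\end{proof}

In particular $\beta$ is $\pi_1$--injective on each $\cA_\iota$. So $G$ splits as a graph of groups with one vertex group $\Sigma$ and edge groups $\pi_1(\cA_\iota)$.

\subsection{Runs}
Let $w,w'$ be nontrivial cyclically reduced words in $\cL$. We say that $\iota$ \emph{takes $w$ to $w'$} if $w$ labels a closed path $\ell$ in $\cA_\iota$ and $w'$ is the cyclic reduction of $\beta(\ell)$. A \emph{run} is a sequence of such steps. By Lemma \ref{lem:blocks}, nonblank letters never cancel, and $|w'|\ge2|w|$.

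\begin{lemma}\label{lem:runs}
A sequence of instructions occurs in a run if and only if it is an executable path.
\end{lemma}

\begin{proof}
The \emph{$j$--trace} of $w$ is the unreduced cyclic word of the $j$--kinds occurring in $w$, with their signs. Instructions for the other stack preserve it. Call a trace \emph{good} if it is empty or contains an awake kind. After $\mathrm{push}_j(\gamma)$ the trace contains an awake $m_\gamma$, so it is good.

We claim that a run in which all instructions for stack $j$ are matched returns a good $j$--trace to itself. By induction, it suffices to consider a push followed by its matching pop, and to assume that the instructions between them restore the trace. If the original trace is empty, the push creates only markers and the pop deletes them. Otherwise the push creates at least one pair $b\,\kappa'\,b^{-1}$, and these pairs account for all the awake brackets. The path read by the pop is then forced to be at \emph{in} exactly inside the pairs. So the pop deletes the new markers and brackets, and wakes exactly the letters that the push put to sleep. This proves the claim.

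The instructions of a run form a path, because letters record states. By the claim, the awake markers created by $\mathrm{push}_j(\gamma)$ are present at the matching pop, which can read them only if its symbol is $\gamma$. So the path is executable.

Conversely, given an executable path, start from a single blank letter of its initial state. A push can read any word of the right state. By the claim, an unmatched pop meets an empty trace, and a matched pop meets the trace left by its push. In both cases the word labels a closed path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:machine}]
Suppose that the machine is not mortal. By the proof of Lemma \ref{lem:runs}, for every $L$ there is a run $w_0,\dots,w_L$ with $|w_0|=1$. By \eqref{eq:edge}, $w_{l+1}$ is a conjugate of $w_l$ by a word of length at most $2$. So $w_L$ has length $O(L)$ in $G$, and at least $2^L$ in $F$. Thus $F$ is distorted in $G$. Since $F$ is undistorted in $\Sigma$, the subgroup $\Sigma$ is distorted too.

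Suppose that the machine is mortal. We show that the splitting of $G$ is acylindrical. Orient each edge of the Bass--Serre tree from the end given by the labels to the end given by $\beta$. Let $g\ne1$ fix a segment of $L$ edges. It translates along an axis in each corresponding edge space, which is the universal cover of some $\cA_\iota$. Since $F$ is malnormal in $\Sigma$, at an interior vertex of the segment both edge spaces attach to the same lift of the rose. After reduction, both axes map onto the axis of $g$ in this tree.

If both edges pointed toward that vertex, Lemma \ref{lem:blocks} would show that their edge spaces contain lifts of one edge of $\cA$ attached along the same path. The two edges would then coincide. So the segment consists of at most two directed segments leaving a common vertex, and one has length at least $L/2$. The quotients of the axes by $\langle g\rangle$ along it form a run. By Lemma \ref{lem:runs}, $L$ is bounded.

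By Theorem \ref{th:acyl}, $\Sigma$ is quasiconvex in $G$, and hence so is $F$.
\end{proof}

\section{Proof of Theorem \ref{th:fixed}}\label{sec:fixed}
We use two classical facts \cite[Chapter IV.4]{LS}. Finiteness of a finitely presented group is undecidable (Adian--Rabin), and $F_2\times F_2$ has a finitely generated subgroup with unsolvable membership problem (Mihailova).

Take a finite presentation of $F_2\times F_2$, and add an alphabet $\cL$ with two types. Impose a relation \eqref{eq:relation} for each original relator $r$, and for each word $r=x^{\pm1}ax^{\mp1}$ with $x$ an original generator and $a\in\cL$. This is Rips's construction. It gives the fundamental group $G$ of a directed complex and a surjection $G\to F_2\times F_2$ with kernel $\langle\cL\rangle$. The kernel is infinite because $G$ is hyperbolic.

Adding a relator made of twelve new generators gives a directed complex for $G*F_{11}$. Apply Theorem \ref{th:embed} to it. We obtain a finite index subgroup $G_0\le G$, an element $1\ne z\in F_{11}$, and an embedding of $G_0*\langle z\rangle$ in some $\Mod(S;p)$. This group injects into $\Mod(S)$ as a purely pseudo-Anosov subgroup, and $G_0$ is convex cocompact there.

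\begin{proof}[Proof of (1)]
Given a finite presentation of a group $L$ on $r\ge2$ generators, regard $F_r$ as a finite index subgroup of $F_2$. The fiber product of two copies of $F_r\to L$ has a computable finite generating set. It has finite index in $F_2\times F_2$ if and only if $L$ is finite.

Let $H$ be its preimage in $G$. Since $H$ contains an infinite normal subgroup of $G$, its limit set is all of $\partial G$. So $H$ is undistorted if and only if it has finite index. Generators of $H\cap G_0$ can be computed, and by \eqref{ob:sub} this group is convex cocompact if and only if $L$ is finite.
\end{proof}

\begin{proof}[Proof of (2)]
Let $H_0$ be the preimage in $G_0$ of Mihailova's subgroup. It is finitely generated and has unsolvable membership problem. Let $\alpha\in\pi_1(S)\le\Mod(S;p)$ be the point push along an essential simple loop. For $w\in G_0$, put
$$H_w=\langle\, H_0,\ z,\ \alpha\,wzw^{-1}\rangle\le\Mod(S;p).$$
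If $w\in H_0$, then $\alpha\in H_w$. If $w\notin H_0$, normal forms in $G_0*\langle z\rangle$ show that $H_0$, $\langle z\rangle$ and $\langle wzw^{-1}\rangle$ generate their free product. Then $H_w$ maps injectively to $\Mod(S)$, and its nontrivial elements have pseudo-Anosov image. They are therefore pseudo-Anosov in $\Mod(S;p)$.

To return to a closed surface, fix a finite regular cover $S'\to S$ branched exactly over $p$. A finite index subgroup of $\Mod(S;p)$ lifts to $S'$. Let $H_w'\le\Mod(S')$ consist of all lifts of the elements of $H_w$ in this subgroup. Its generators can be computed from $w$.

If $w\notin H_0$, each element of $H_w'$ is a deck transformation or a lift of a pseudo-Anosov map. The latter is pseudo-Anosov on $S'$, since every preimage of $p$ is ramified. If $w\in H_0$, then a power of $\alpha$ lifts to a nontrivial multitwist in $H_w'$. Thus $H_w'$ is purely pseudo-Anosov if and only if $w\notin H_0$.
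\end{proof}

\end{document}
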